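\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Cr}{\operatorname{Cr}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\mm}{\mathfrak{m}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Torsion subgroups of Cremona groups]{Finitely generated torsion subgroups of Cremona groups in positive characteristic are finite}
\author{Claude}
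\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a finitely generated torsion group of birational transformations of a variety of any dimension over a field of positive characteristic is finite. This solves the Burnside problem for Cremona groups and for groups of polynomial automorphisms in characteristic $p$. Over $\overline{\F}_p$, it answers in every dimension Favre's question on finitely generated groups of algebraic elements.
\end{abstract}

\maketitle

\section{Introduction}

The Cremona group $\Cr_n(k)$ consists of the birational transformations of $\p^n$ over a field $k$. Much of the work on it, and on the group $\Bir(X)$ of a general variety $X$, asks which theorems on linear groups remain true for birational transformations. One of the oldest such theorems, due to Burnside and Schur, and to Kaplansky in positive characteristic, says that a finitely generated linear torsion group is finite. For surfaces, its birational analogue comes from actions on an infinite dimensional hyperbolic space \cite{Cantat} and on cube complexes \cite{LPU}. Our aim is to prove it in characteristic $p$ in all dimensions.

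Let $X$ be a projective variety of dimension $n$ with an ample class $H$. The \emph{degree} of $g\in\Bir(X)$ is $\deg(g)=g^*H\cdot H^{n-1}$. A subgroup is \emph{bounded} if the degrees of its elements are bounded, and $g$ is \emph{algebraic} if $\langle g\rangle$ is bounded. Favre \cite{Favre} asked whether a finitely generated subgroup of $\Cr_2(k)$ consisting of algebraic elements is bounded. Lonjou, Przytycki and Urech \cite{LPU} proved this for all surfaces over all fields. Over $\overline{\F}_p$ the algebraic elements are the elements of finite order, so there the question is exactly the Burnside problem. Finite generation is needed: the maps
\begin{equation}\label{eq:example}
(x,y)\mapsto (x,y+P(x)),\qquad P\in\F_p[x],
\end{equation}
form an unbounded group of exponent $p$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $X$ be a variety over a field $k$ of characteristic $p>0$. Every finitely generated torsion subgroup of $\Bir(X)$ is finite.
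\end{theorem}

\begin{remark}\label{rem:closed}
We may assume that $k$ is algebraically closed. Indeed, a subgroup of finite index fixes pointwise the algebraic closure $k_1$ of $k$ in $k(X)$. It then acts faithfully on the field $(k(X)\otimes_{k_1}\bar k)_{\mathrm{red}}$, which has the same transcendence degree over $\bar k$.
\end{remark}

\begin{remark}
As far as we know, Theorem~\ref{thm:main} was open for $n\geq 3$, even for polynomial automorphisms of $\mathbb{A}^n$ over $\F_p$. In characteristic zero, Bass and Lubotzky \cite{BL} treated groups of automorphisms by showing that suitable congruence subgroups are torsion-free. Cantat and Xie \cite{CX} developed this $p$-adic method for birational actions. In characteristic $p$, torsion elements can be tangent to the identity to any order, as in~\eqref{eq:example}. In fact, the formal version of Theorem~\ref{thm:main} is false already in dimension one. The group $\Aut(\F_p[[t]])$ contains every finitely generated pro-$p$ group \cite{Camina}, and hence contains infinite finitely generated $p$-groups.
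\end{remark}

\subsection{Applications}
Theorem~\ref{thm:main} extends the result of \cite{LPU} over $\overline{\F}_p$ to all dimensions.

\begin{corollary}\label{cor:favre}
Let $X$ be a projective variety over $\overline{\F}_p$, and let $G<\Bir(X)$ be a finitely generated group of algebraic elements. Then $G$ is finite. In particular, it is bounded, and it acts by automorphisms on a projective model of $X$.
\end{corollary}

Reduction modulo $p$ then removes the hypothesis on the characteristic.

\begin{theorem}\label{thm:general}
Let $k$ be any field. Torsion subgroups are locally finite in $\Bir(X)$ for every variety $X$ over $k$, and in $\Aut_k(S)$ for every finitely generated commutative $k$-algebra $S$.
\end{theorem}

Thus no Cremona group contains a Grigorchuk or Gupta--Sidki torsion group, or a Tarski monster. We do not settle Favre's question in higher dimension over fields that are not algebraic over $\F_p$.

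\subsection{Invariant correspondences}
The proof for surfaces splits according to whether the group preserves a fibration. In characteristic $p$ our construction first produces a weaker structure. Let $k$ be algebraically closed and let $K=k(X)$.

\begin{defin}
A \emph{correspondence} is an irreducible closed subvariety $Z$ with $\Delta\subsetneq Z\subsetneq X\times X$, where $\Delta$ is the diagonal. The group $\Bir(X)$ acts diagonally on the set of correspondences. A subgroup $G<\Bir(X)$ is \emph{imprimitive} if its action on $K$ extends to an action on a finite extension $K'$ that preserves a subfield $K''\supset k$ with $0<\operatorname{trdeg}_kK''<n$.
\end{defin}

\begin{theorem}\label{thm:corr}
Let $k$ be algebraically closed of characteristic $p$, and let $G<\Bir(X)$.
\begin{enumerate}
\item If $G$ preserves a correspondence, then $G$ is bounded or imprimitive.
\item If $G$ is a finitely generated torsion group and no correspondence has a finite $G$-orbit, then $G$ is bounded.
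\end{enumerate}
\end{theorem}

Theorem~\ref{thm:main} follows by induction on $n$. The proof of (2) has three stages. In Section~\ref{sec:growth} we show that the degrees in $G$ grow polynomially in the word length. Hence large balls of $G$ almost preserve a polarisation of polynomial degree. In Section~\ref{sec:corr} we show that this polarisation generates, up to a constant, as many jets as its volume allows. In Section~\ref{sec:main} we deduce that the ball has an image of polynomial size in a suitable reduction of $G$ over a finite field. The structure theorem for approximate groups then bounds the diameter of the reduction, and with it the degrees.

\section{Preliminaries}

Until Section~\ref{sec:last}, the field $k$ is algebraically closed, $X$ is an irreducible projective variety of dimension $n\geq1$, and $K=k(X)$. For a finitely generated group $G$, we denote by $T$ a finite symmetric generating set containing the identity, so that $T^m$ is the ball of radius $m$. For subspaces $V,V'$ of a field, $VV'$ is the span of the products, and $V^N=V\cdots V$. In characteristic $p$, the letters $q,q'$ denote powers of $p$, and $M^{[q]}$ is the subfield of $q$-th powers of a field $M$.

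\subsection{Divisor classes and degrees}
A \emph{class} is an element of the direct limit of the real N\'eron--Severi spaces of the normal projective models of $K$. The group $\Bir(X)$ acts on classes by pull-back, and preserves intersection numbers, nefness, bigness and pseudo-effectivity. We write $D\leq D'$ if $D'-D$ is pseudo-effective. For nef classes $D,D_i$ and a nef and big class $L$, we have
\begin{gather}
D\leq n\,\frac{D\cdot L^{n-1}}{L^n}\,L,\label{eq:siu}\\
(D^j\cdot D_1\cdots D_{n-j})\,(L^n)\leq c_n\,(D^j\cdot L^{n-j})\,(L^j\cdot D_1\cdots D_{n-j}),\label{eq:dang}
\end{gather}
where $c_n\geq1$ depends only on $n$. These are Siu's inequality \cite[Theorem~2.2.15]{Laz} and its extension by Dang. Both hold in any characteristic \cite[Section~3]{Dang}.

A \emph{system} is a finite dimensional $k$-subspace $V\subset K$ that contains $1$ and generates the field $K$. It defines a birational map onto a projective variety, whose normalisation we denote by $X_V$. Let $L_V$ be the pull-back to $X_V$ of the hyperplane at infinity. Then $L_{VV'}=L_V+L_{V'}$ and $L_{g^*V}=g^*L_V$. Put $\Gamma_N(V)=H^0(X_V,NL_V)\subset K$. By the finiteness of normalisation, there are $h\in K^*$ and $N_0$ such that
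\begin{equation}\label{eq:conductor}
h\,\Gamma_N(V)\subset V^{N+N_0}\qquad\text{for all }N\geq0.
\end{equation}

We fix a system $W$, spanned by $1,x_1,\dots,x_l$, and take $H=L_W$. By \eqref{eq:siu}, another choice of $H$ changes degrees by a bounded factor. Put $\deg_j(g)=(g^*H)^j\cdot H^{n-j}$, so that $\deg=\deg_1$. By \eqref{eq:dang},
\begin{equation}\label{eq:submult}
\deg_j(gg')\leq c_n\deg_j(g)\deg_j(g').
\end{equation}
Let $\lambda(g)=\lim_m\deg(g^m)^{1/m}$. For $f\in K$, let $\delta(f)$ be the least $d$ such that $f$ is a quotient of two elements of $W^d$. Put $\delta(g)=\max_i\delta(g^*x_i)$.

\begin{lemma}\label{lem:delta}
There is $C>0$ with $C^{-1}\deg(g)\leq\delta(g)\leq C\deg(g)$ for all $g\in\Bir(X)$.
\end{lemma}

\begin{proof}
Taking a common denominator gives $g^*H\leq l\,\delta(g)H$, which proves the first inequality. The polar divisor of $f=g^*x_i$ on $X_W$ has degree $d\leq\deg(g)$. Push it forward by a finite linear projection to $\p^n$ and pull it back. This gives a non-zero $Q\in\Gamma_d(W)$ with $fQ\in\Gamma_d(W)$. By \eqref{eq:conductor}, we get $\delta(f)\leq d+N_0$.
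\end{proof}

\subsection{Bounded subgroups and bounded sets}

\begin{lemma}\label{lem:bounded}
A bounded finitely generated torsion subgroup $G<\Bir(X)$ is finite.
\end{lemma}

\begin{proof}
The transformations given by forms of degree at most $d$ make up a closed algebraic subset of $\Bir(X)$, and a closed finite dimensional subgroup with finitely many components is an algebraic group \cite{RUS}. So $G$ lies in an algebraic group. After passing to a subgroup of finite index, it lies in an extension of an abelian variety by a linear group. Its image in the abelian variety is finite. The kernel is a finitely generated linear torsion group, hence finite \cite[Chapter~4]{Wehr}.
\end{proof}

Let $\Omega$ be an algebraically closed extension of $k$ of infinite transcendence degree, and let $B\subset\Omega$ be a finitely generated extension of $k$. A subset of $\Omega$ is \emph{$B$-bounded} if all its elements are quotients of elements of one finite dimensional $B$-subspace $U\subset\Omega$. Sums, products and quotients of two $B$-bounded sets are $B$-bounded.

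\begin{lemma}\label{lem:sets}
Let $\Phi$ be a $B$-bounded subset of a finitely generated extension $M\subset\Omega$ of $k$.
\begin{enumerate}
\item For each $d$, the roots in $M$ of the monic polynomials of degree $d$ with coefficients in $\Phi$ form a $B$-bounded set.
\item In characteristic $p$, if $\partial\colon M\to M$ is $M^{[q]}$-linear, then $\partial(\Phi)$ is $B$-bounded.
\item If $M$ and $B$ are linearly disjoint over $k$, then the elements of $\Phi$ are quotients of elements of one finite dimensional $k$-subspace of $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U$ be as in the definition, and let $E$ be the field generated by $B$, $M$ and $U$.

(1) After enlarging $U$, the coefficients of each polynomial have numerators in $U$ and a common denominator $Q\in U$. If $f$ is a root and $t$ is a variable, then $Qft$ is integral over the graded algebra $B[Ut]$. The integral closure of this algebra in $E(t)$ is a finite module. So $Qf$ lies in a fixed finite dimensional $B$-space.

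(2) For large $e$, the field $E'=EM'$ is separable over $M'=M^{1/p^e}$. Put $q'=qp^e$ and extend $\partial$ to a map $M'\to M'$ that is linear over $M^{[q]}=M'^{[q']}$. By separability, $M'$ and $E'^{[q']}$ are linearly disjoint over $M'^{[q']}$. Hence $\partial$ extends to an $E'^{[q']}$-linear map $E'\to E'$, and $\partial(P/Q)=\partial(PQ^{q'-1})/Q^{q'}$. The space $U^{q'}$ has finite dimension over $B^{[q']}$, and therefore so does $\partial(U^{q'})$.

(3) Taking coordinates in a basis of $\Omega$ over the field $BM$, and clearing denominators, we may assume that $U\subset B\otimes_kU_0$ with $U_0\subset M$ of finite dimension. Now take coordinates of the equation $fQ=P$ in a basis of $B$ over $k$.
\end{proof}

\subsection{Reduction to finite fields}\label{sec:reduction}
Let $G<\Bir(X)$ be finitely generated. We may take $l=n+1$, so that $x_1,\dots,x_{n+1}$ satisfy one irreducible equation $F=0$. After a linear change of coordinates, $F$ contains the monomial $x_{n+1}^{\deg F}$ with coefficient $1$. Choose a finitely generated ring $A\subset k$ such that $F\in A[x]$ and $T$ is defined over the fraction field of $A$. Put $\XX=\Spec A[x]/(F)$. After inverting an element of $A$, we may assume that
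\begin{itemize}
\item $A$ is smooth over $\Z$ or over $\F_p$,
\item the fibres $X_s$ of $\XX\to\Spec A$ are geometrically integral, and
\item each element of $T$ is an isomorphism between open subsets of $\XX$ that meet every fibre.
\end{itemize}
Then $G$ acts on the local ring of $\XX$ at the generic point of $X_s$. This gives a homomorphism $G\to\Bir(X_s)$, $g\mapsto g_s$, with image $G_s$. We define $W$, $H$ and $\delta$ on $X_s$ using the same coordinates.

The monomials of degree less than $\deg F$ in $x_{n+1}$ form an $A$-basis of $\OO(\XX)$. Those of total degree at most $d$ form a basis of $W^d$ on every fibre. For $f=P_0/Q_0$ we have
\begin{equation}\label{eq:rank}
\delta(f)>d\iff (P,Q)\mapsto PQ_0-P_0Q\ \text{ is injective on }W^d\oplus W^d.
\end{equation}
In particular, $\delta$ does not change under extension of the ground field.

\begin{lemma}\label{lem:semi}
For all $g,g_1,\dots,g_n\in G$, we have $\delta(g_s)\leq\delta(g)$ and
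\[
g_{1,s}^*H\cdots g_{n,s}^*H\leq g_1^*H\cdots g_n^*H.
\]
\end{lemma}

\begin{proof}
Write $g^*x_i=P_0/Q_0$ with $P_0,Q_0\in A[x]$ and $Q_0\neq0$ on $X_s$. The first inequality follows from \eqref{eq:rank}, since ranks do not increase under specialisation. For the second (compare \cite{Xie}), pass to a discrete valuation ring dominating the local ring of $s$. The closure of the graph of $(g_1,\dots,g_n)$ in a product of projective spaces is flat over this ring. Its special fibre contains the graph of $(g_{1,s},\dots,g_{n,s})$, and the other components contribute non-negatively.
\end{proof}

\section{Degree growth}\label{sec:growth}

In this section the characteristic is arbitrary. Put $D_T(m)=\max_{g\in T^m}\deg(g)$.

\begin{proposition}\label{prop:poly}
Let $G<\Bir(X)$ be finitely generated, with $\lambda(g)=1$ for all $g\in G$. Then $D_T(m)=O(m^b)$ for some $b$ depending only on $n$.
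\end{proposition}

For the iterates of one map, a polynomial bound is a theorem of Hu \cite{Hu}. Lemma~\ref{lem:subexp} below is modelled on the Berger--Wang theorem for matrices \cite{BW} and on Kalinin's closing argument \cite{Kalinin}. Lemma~\ref{lem:bochi} is modelled on Bochi's inequality \cite{Bochi}. The idea of deriving recursive inequalities between pull-backs from \eqref{eq:siu} is taken from Xie \cite{Xie}.

\subsection{Subexponential growth}

\begin{lemma}\label{lem:subexp}
Under the hypotheses of Proposition~\ref{prop:poly}, $\lim_m D_T(m)^{1/m}=1$.
\end{lemma}

\begin{proof}
The limit exists by \eqref{eq:submult}. Suppose that it exceeds $1$. Let $\sigma$ be the shift of $T^{\Z}$. For $\omega\in T^{\Z}$ and $a\leq b$, put $\omega_{a,b}=\omega_{b-1}\circ\dots\circ\omega_a$. For an ergodic invariant probability measure, Kingman's theorem gives constants $\chi_j$ with $\frac1m\log\deg_j(\omega_{0,m})\to\chi_j$ almost surely. For a continuous subadditive cocycle over a compact space, the growth rate of the maximum is attained by an ergodic measure \cite[Appendix~A]{Morris}. So we can fix a measure with $\chi_1>0$.

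Choose $0<\theta<\chi_1$ such that the numbers $\chi_j-j\theta$, $0\leq j\leq n$, are distinct. Let $\chi$ be their maximum, attained at $j_0$, and let $\gamma>0$ be its distance to the next one. Fix $0<\varepsilon<\min(\gamma/20,\chi_1-\theta)$. An interval $[a,b]$ is \emph{regular} for $\omega$ if
\[
|\log\deg_j(\omega_{a,b})-\chi_j(b-a)|\leq\varepsilon(b-a)\qquad\text{for all }j.
\]
Define $f_i\in G$ by $f_0=\mathrm{id}$ and $f_{i+1}=\omega_i\circ f_i$, and put $M_i=e^{-\theta i}f_i^*H$.

\emph{Step 1. For large $\ell$ the following holds for every $\omega$. If $u=b-a$ and $v=c-b$ are at least $\ell$, with $1/8\leq u/v\leq8$, and $[a,b]$, $[b,c]$, $[a,c]$ are regular, then $2M_b\leq M_a+M_c$.}

After shifting $\omega$, we may assume that $b=0$. Put $L=M_a+M_c$. Then
\[
L^n\geq M_c^{j_0}\cdot M_a^{n-j_0}\geq e^{\theta un}e^{(\chi-\varepsilon)(u+v)}.
\]
For $0\leq i<n$, one of $i,i+1$ differs from $j_0$. So \eqref{eq:dang} gives
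\begin{align*}
M_b\cdot M_c^i\cdot M_a^{n-1-i}
&\leq c_ne^{\theta un}\,e^{-\theta(i+1)u}\deg_{i+1}(\omega_{a,b})\,e^{-\theta iv}\deg_i(\omega_{b,c})\\
&\leq c_ne^{\theta un}e^{(\chi+\varepsilon)(u+v)-\gamma\min(u,v)}.
\end{align*}
Since $u+v\leq9\min(u,v)$, inequality \eqref{eq:siu} yields $M_b\leq n2^{n-1}c_ne^{-\gamma\ell/10}L$.

\emph{Step 2. For almost every $\omega$ there is $\ell$ such that every interval $[a,b]$ with $b-a\geq\ell$ and $|a|\leq2(b-a)$ is regular.}

Let $\eta>0$ be small. By Egorov's theorem, Kingman's convergence is uniform on a set $E$ of measure greater than $1-\eta$. By Birkhoff's theorem, for almost every $\omega$ and all large $m$, each $a$ with $|a|\leq2m$ is within $7\eta m$ of some $a'$ with $\sigma^{a'}\omega\in E$. The interval $[a',a'+m]$ is then regular with $\varepsilon/2$ in place of $\varepsilon$. By \eqref{eq:submult} and the symmetry of $T$, moving an endpoint by one changes $\log\deg_j$ by a bounded amount. So $[a,a+m]$ is regular if $\eta$ is small enough.

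\emph{Step 3. We find $g\in G$ with $\lambda(g)>1$.}

Choose a large $\ell$ and a set of positive measure whose elements satisfy Step~2 with this $\ell$ and agree in the positions $-\ell,\dots,-1$. By Poincar\'e recurrence, it contains $\omega$ and $\sigma^m\omega$ for some $\omega$ and some $m\geq3\ell$. Let $r$ satisfy $3\cdot2^r\ell\leq m<6\cdot2^r\ell$, and cut $[0,m]$ into blocks at the points
\[
0,\ \ell,\ 2\ell,\ 4\ell,\ \dots,\ 2^r\ell,\ m-2^r\ell,\ \dots,\ m-2\ell,\ m-\ell,\ m.
\]
Adjacent blocks have lengths with ratio at most $8$. Every block, and every union of two adjacent blocks, is regular, by Step~2 for $\omega$ or for $\sigma^m\omega$. Let $\omega'$ be the $m$-periodic sequence that agrees with $\omega$ in the positions $0,\dots,m-1$. It also agrees with $\omega$ in the positions $-\ell,\dots,-1$, so $[-\ell,\ell]$ is regular for $\omega'$.

Extend the cutting points periodically to a sequence $0=t_0<t_1<\cdots$, and form the classes $M_i$ for $\omega'$. By Step~1, the sequence $u_i=M_{t_i}\cdot H^{n-1}$ is convex. Also $u_1\geq e^{(\chi_1-\theta-\varepsilon)\ell}\geq H^n=u_0$. Hence $u_i\geq u_0$ for all $i$. This gives $\lambda(\omega_{0,m})\geq e^{\theta m}>1$, a contradiction.
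\end{proof}

\subsection{Polynomial growth}

\begin{lemma}\label{lem:sup}
In any non-empty finite set $\mathcal M$ of nef and big classes there are $M_1,\dots,M_n$, not necessarily distinct, with $M\leq3^n(M_1+\dots+M_n)$ for all $M\in\mathcal M$.
\end{lemma}

\begin{proof}
Choose them to maximise $v=M_1\cdots M_n$, and let $L$ be their sum. Then $L^n\geq n!\,v$ and $M\cdot L^{n-1}\leq n^{n-1}v$. Apply \eqref{eq:siu} and $n^n/n!\leq3^n$.
\end{proof}

For a nef and big class $L$, let $\|T\|_L$ be the least $c$ with $g^*L\leq cL$ for all $g\in T$. Then $\|T^m\|_L$ is submultiplicative in $m$. By \eqref{eq:siu}, it equals $D_T(m)$ up to a factor that is bounded independently of $m$.

\begin{lemma}\label{lem:bochi}
There is $C=C(n)$ with the following property. If $D_T(m)^{1/m}\to1$, then for every nef and big class $L$ there is a nef and big class $L'$ with
\[
\|T\|_{L'}\leq C,\qquad L\leq CL',\qquad L'\leq C\|T\|_L^n\,L.
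\]
\end{lemma}

\begin{proof}
Put $c=2n3^n$. Apply Lemma~\ref{lem:sup} to the classes $c^{-(i+1)^2}g^*L$ with $0\leq i\leq n$ and $g\in T^i$. It selects $n$ pairs $(i_a,g_a)$. Choose $j\in\{0,\dots,n\}$ different from all $i_a$, and put $\rho=c^{2j+2}$. For $i\neq j$ we have $(i+1)^2-(j+1)^2\geq(2j+2)(i-j)+1$. Therefore
\[
\rho^{-j}g^*L\leq\frac1{2n}\sum_{a=1}^n\rho^{-i_a}g_a^*L\qquad\text{for all }g\in T^j.
\]
Put $u_m=\rho^{-m}\max_{g\in T^m}g^*L\cdot L^{n-1}$. This sequence is bounded, since $\rho>1$. Pull back the last inequality by the elements of $T^m$ and intersect with $L^{n-1}$. We get $u_{j+m}\leq\frac12\sup_iu_i$ for all $m\geq0$. So the supremum is attained at an index less than $j$, and it is at most $\|T\|_L^n(L^n)$. With $\rho_0=c^{2n+2}$, inequality \eqref{eq:siu} gives
\[
\|T^m\|_L\leq n\rho_0^m\|T\|_L^n\qquad\text{for all }m.
\]

Now let $\mathcal M$ consist of the classes $(2\rho_0)^{-m}g^*L$ with $m\geq0$ and $g\in T^m$. They are all at most $n\|T\|_L^n\,L$, and all but finitely many are at most $L\in\mathcal M$. So Lemma~\ref{lem:sup} gives a sum $L'$ of $n$ elements of $\mathcal M$ with $M\leq3^nL'$ for all $M\in\mathcal M$. For $g\in T$ we have $g^*\mathcal M\subset2\rho_0\mathcal M$. Hence $C=2n3^n\rho_0$ works.
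\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:poly}]
By Lemma~\ref{lem:subexp}, Lemma~\ref{lem:bochi} applies to every power of $T$. Put $L_0=H$, and let $L_{i+1}$ be the class that it gives for $T^{2^i}$ and $L_i$. For $i\geq1$ we have $\|T^{2^i}\|_{L_i}\leq C^2$. Hence $L_i\leq CL_{i+1}$ and $L_{i+1}\leq C^{2n+1}L_i$. It follows that $\|T^{2^i}\|_H=O(C^{(2n+2)i})$.
\end{proof}

\section{Correspondences and jets}\label{sec:corr}

In this section and the next one, $k$ has characteristic $p$. Let $(R,\mm)$ be the local ring of $X\times X$ along $\Delta$. It is a localisation of $K\otimes_kK$, and it is regular of dimension $n$. Correspondences are the prime ideals of $R$ other than $0$ and $\mm$. The function field $M$ of a correspondence is generated by the images $K_1,K_2$ of the two copies of $K$. It has the same transcendence degree $\nu$ over both, and $0<\nu<n$.

\subsection{Groups preserving a correspondence}
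We recover a point from the jet of its corresponding subvariety at another point, and then propagate boundedness along chains. The first idea is that of Pillay and Ziegler \cite{PZ}. The second is analogous to the method of Segre sets \cite{BER}.

\begin{proof}[Proof of Theorem~\ref{thm:corr}(1)]
Suppose that $G$ preserves the correspondence $Z$ and is not imprimitive. Then $G$ acts on $M=k(Z)$. It preserves the algebraic closure $K_i'$ of $K_i$ in $M$, which is a finite extension of $K_i$. The invariant field $K_1'\cap K_2'$ has transcendence degree less than $n$, since $\nu>0$. So $K_1'\cap K_2'=k$.

Consider all relations
\begin{equation}\label{eq:relation}
f_0=c_1f_1+\dots+c_rf_r,\qquad f_i\in K_2,\quad c_i\in K_1',
\end{equation}
in which $f_1,\dots,f_r$ are linearly independent over $K_1'$. Their coefficients $c_i$ generate over $k$ an invariant subfield $K_0\subset K_1'$. Since $\nu<n$, the fields $K_1'$ and $K_2$ are not linearly disjoint over $k$, so $K_0\neq k$. Hence $K_1'$ is algebraic over $K_0$.

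\emph{Step 1. Embed $M$ in $\Omega$ over $k$, and let $B\subset\Omega$ be finitely generated over $k$. If all $G$-orbits in $K_2$ are $B$-bounded, then so are all $G$-orbits in $K_1$.}

By Lemma~\ref{lem:sets}(1), the elements with $B$-bounded orbit form a subfield that is algebraically closed in $M$. So it suffices to treat the coefficients of a relation \eqref{eq:relation}. The fields $M_q=K_1'M^{[q]}$ are $G$-invariant. Their intersection is $K_1'$, because $M$ is a finitely generated extension of $K_1'$ in which $K_1'$ is algebraically closed. Hence $f_1,\dots,f_r$ are linearly independent over some $M_q$, and then so are $g^*f_1,\dots,g^*f_r$ for every $g\in G$. Let $\partial_j\colon M\to M_q$ be the finitely many coordinates in a basis of $M$ over $M_q$. The $g^*c_i$ form the unique solution of the linear system
\[
\partial_j(g^*f_0)=\sum_i(g^*c_i)\,\partial_j(g^*f_i).
\]
As $g$ varies, the coefficients of this system stay in a $B$-bounded set by Lemma~\ref{lem:sets}(2). By Cramer's rule, so do the $g^*c_i$.

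\emph{Step 2. The group $G$ is bounded.}

A \emph{chain} is a sequence $z_0,\dots,z_j\in X(\Omega)$ such that each $(z_{i+1},z_i)$ is a generic point of $Z$ over $k$. Each $z_i$ is generic in $X$, so it identifies $K$ with $k(z_i)$. Choose a chain that maximises the transcendence degree $t=\operatorname{trdeg}(z_j/z_0)$ of $k(z_0,z_j)$ over $k(z_0)$. Extend it by a point $z_{-1}$ that is algebraically independent from $z_j$ over $k(z_0)$. Then
\[
t\geq\operatorname{trdeg}(z_j/z_{-1})\geq\operatorname{trdeg}(z_j/z_{-1},z_0)=t.
\]
So the locus of $z_j$ over $\overline{k(z_{-1},z_0)}$ is defined over both $\overline{k(z_0)}$ and $\overline{k(z_{-1})}$, and hence over their intersection. The minimal polynomial over $k(z_0,z_{-1})\cong M$ of an element of this intersection has coefficients in $K_1'\cap K_2'=k$. Thus the locus is defined over $k$. Since $z_j$ is generic in $X$, we get $t=n$.

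Put $B=k(z_0)$. The orbits in $k(z_0)$ are trivially $B$-bounded. By Step~1 and induction, so are the orbits in $k(z_j)$. Since $t=n$ and $k$ is algebraically closed, $k(z_j)$ and $B$ are linearly disjoint over $k$. By Lemma~\ref{lem:sets}(3), the function $\delta$ is bounded on $G$. We conclude by Lemma~\ref{lem:delta}.
\end{proof}

\subsection{Almost invariant polarisations}
A system $V$ \emph{generates $a$-jets} at a smooth point $x$ if it lies in $\OO_x$ and maps onto $\OO_x/\mm_x^{a+1}$. It does so \emph{generically} if $K\otimes V$ maps onto $R/\mm^{a+1}$.

\begin{proposition}\label{prop:jets}
For each integer $c\geq2$ there is an integer $C=C(n,p,c)$ with the following property. Let $G<\Bir(X)$ be generated by $T$, and suppose that no correspondence has a finite $G$-orbit. Let $V$ be a system with $g^*L_V\leq(c-1)L_V$ for all $g\in T^C$, and put $d=L_V^n$. Then $V^{Cd}$ generically generates $a$-jets for $a=\lceil d^{1+1/n}\rceil$.
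\end{proposition}

In characteristic zero, the base loci used below are controlled by differentiating with respect to the base-point \cite{EKL,HK,AI}. In characteristic $p$ this loses an inseparability factor, on which we have no bound. The key point of Step~2 is that the same factor appears in an upper and a lower estimate, and cancels. The count of components is in the spirit of \cite{Philippon}. Step~3 uses the trace of Frobenius as in \cite{MS}.

\begin{proof}
Project generically to $\p^{n+1}$ and divide by a non-zero element of the resulting subspace. This does not change the class $L=L_V$, and it suffices to prove the conclusion for the new system. So we may assume that $V$ is spanned by $1,y_1,\dots,y_{n+1}$, where the $y_i$ satisfy an irreducible equation $F_V$ of degree $d$. Write $\Gamma_N=\Gamma_N(V)$. Let $Y$ be the base change of $X_V$ to $K$. Then $R$ is the local ring of $Y$ at a smooth $K$-point $\eta$, and $H^0(Y,NL)=K\otimes\Gamma_N\subset R$. We write $\ord$ for the $\mm$-adic order.

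Let $J_q\subset R$ be generated by the elements $(f\otimes1-1\otimes f)^q$, $f\in K$. These elements lie in $K^{[q]}\otimes K$, and they generate the intersection of this ring with $\mm$. We have $\mm^{nq}\subset J_q\subset\mm^q$ and $R/J_q=K\otimes_{K^{[q]}}K$.

\emph{Step 1. Base loci.}

Let $w$ be the supremum of $\ord(s)/N$ over all $N\geq1$ and all non-zero $s\in K\otimes\Gamma_N$. It is finite, and a dimension count gives $w\geq d^{1/n}$. For $0<t<w$, let $Z_t\subset\Spec R$ be the common zero locus of all $s\in K\otimes\Gamma_N$ with $\ord(s)>tN$, for all $N$. These sets increase with $t$, and $0\leq\dim Z_t<n$.

Let $g\in T^C$. Since $cL-g^*L$ is big, some multiple $j(cL-g^*L)$ has a non-zero section $f$. If $s\in K\otimes\Gamma_N$ has order greater than $ctN$, then $(1\otimes f^N)(g^*s)^j$ lies in $K\otimes\Gamma_{cjN}$ and has order greater than $tcjN$. As $1\otimes f$ is a unit and $T$ is symmetric,
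\begin{equation}\label{eq:move}
T^C\cdot Z_t\subset Z_{ct}\qquad\text{whenever }ct<w.
\end{equation}

\emph{Step 2. For $t_0=(2c)^{-n}w$, the set $Z_{t_0}$ is the closed point.}

Suppose not. Then two consecutive ones among the $n$ sets $Z_{(2c)^it_0}$, $0\leq i<n$, have the same dimension. So there is $t\geq t_0$ such that, with $\tau=ct$, the sets $Z_t\subset Z_\tau\subset Z_{2\tau}$ have the same dimension $\nu$, where $0<\nu<n$. We will bound the number of $\nu$-dimensional components of $Z_\tau$.

Let $P\subset R$ be the prime ideal of such a component, and let $M=K_1K_2$ be its residue field. Let $Y_P\subset Y$ be the corresponding $K$-subvariety, and put $\deg P=L^\nu\cdot Y_P$. For large $q$, the field $K_2M^{[q]}=K_1^{[q]}K_2$ is separably generated over $K_2$. Hence there is a constant $\iota_P>0$ with
\[
[M:K_2M^{[q]}]=\iota_P\,q^\nu\qquad\text{for all large }q.
\]

For the lower estimate, let $N$ be large and let $wN<q\leq pwN$. The map $K^{[q]}\otimes\Gamma_N\to M$ is injective, since an element of its kernel lies in $J_q$ and so has order greater than $wN$. Its image $U$ lies in $K_2M^{[q]}$. The field $K_1$ contains a basis of $M$ over $K_2M^{[q]}$. Counting dimensions over $K_1^{[q]}$, we obtain
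\[
\iota_P\,q^\nu\dim\Gamma_N\leq q^n\dim_{K_1}(K_1U)\leq q^nh^0(Y_P,NL).
\]
Letting $N\to\infty$ gives
\begin{equation}\label{eq:lower}
d\leq n!\,(pw)^{n-\nu}\,\frac{\deg P}{\iota_P}.
\end{equation}

For the upper estimate, let $N$ be large and divisible, so that the $s\in K\otimes\Gamma_N$ with $\ord(s)>2\tau N$ have zero locus $Z_{2\tau}$. Choose $q$ with $nq\leq\tau N<npq$, and a basis $(b_i)$ of $K$ over $K^{[q]}$. Write such an $s$ as $\sum(b_i\otimes1)s_i$ with $s_i\in K^{[q]}\otimes\Gamma_N$. The maps $s\mapsto s_i$ extend to $(K^{[q]}\otimes K)$-linear endomorphisms of $R$, so they preserve the powers of $J_q$. A monomial of degree $o$ in $n$ generators of $\mm$ lies in $J_q^j$ for some $j$ with $qj\geq o-nq$. Therefore
\[
\ord(s_i)\geq\ord(s)-nq>\tau N.
\]
So $s_i$ lies in $P'=P\cap(K^{[q]}\otimes K)$, and $s\in P'R$. The ring $R_P/P'R_P$ has dimension $q^n$ over $K_2M^{[q]}$ and residue field $M$. Its length is thus $q^{n-\nu}/\iota_P$.

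Now take $n-\nu$ general such sections $s$. They form a system of parameters in each of the regular rings $R_P$, so their intersection multiplicity along $Y_P$ is at least $q^{n-\nu}/\iota_P$. Intersect their divisors successively, discarding at each stage the components contained in the next divisor. The discarded components contain no $Y_P$. Since $L$ is nef, the final cycle has degree at most $N^{n-\nu}d$. Hence
\begin{equation}\label{eq:upper}
\sum_P\frac{\deg P}{\iota_P}\leq\Big(\frac{np}{\tau}\Big)^{n-\nu}d.
\end{equation}

By \eqref{eq:lower} and \eqref{eq:upper}, there are at most $C_0=n!\,(np^2(2c)^n)^n$ components $P$. Take $C\geq C_0$, and let $P$ be a $\nu$-dimensional component of $Z_t$. By \eqref{eq:move}, the increasing sets $T^i\cdot P$, $0\leq i\leq C$, have at most $C_0$ elements. So two consecutive ones are equal, and $P$ is a correspondence with a finite orbit. This is a contradiction.

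\emph{Step 3. Effective generation of jets.}

By Step~2, the Seshadri constant of $L$ at $\eta$, computed over $\bar K$, is at least $t_0$. For an ample divisor and a smooth point, this constant is the limit of $a_N/N$, where $a_N$ is the largest order of jets generated by $NL$ (see \cite[Theorem~5.1.17]{Laz}, whose proof works in any characteristic). With \eqref{eq:conductor}, it follows that $K\otimes V^N$ maps onto $R/\mm^{\lceil t_0N/2\rceil}$ for large $N$. Put $\beta=2n(2c)^nd^{-1/n}\geq2n/t_0$. Since $\mm^{nq}\subset J_q$, the space $V^N$ spans $K$ over $K^{[q]}$ whenever $q$ is large and $N\geq\beta q$.

We now remove the condition that $q$ be large. Let $q$ be arbitrary, let $N=\lceil\beta q\rceil$, and let $q'$ be large. Every polynomial can be written uniquely as $Q=\sum_Iy^I\Phi_I(Q)^{q'}$, where the entries of $I$ are less than $q'$. The maps $Q\mapsto\Phi_I(F_V^{q'-1}Q)$ preserve the ideal $(F_V)$. One of them is non-zero modulo $F_V$, because $F_V^{q'}$ does not divide $F_V^{q'-1}$. It induces a surjective additive map $\kappa\colon K\to K$ with
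\[
\kappa(f^{q'}h)=f\kappa(h),\qquad\kappa(V^{Nq'})\subset V^{N+d}.
\]
The space $V^{Nq'}$ spans $K$ over $K^{[qq']}$. Applying $\kappa$, we see that $V^{N+d}$ spans $K$ over $K^{[q]}$. So $K\otimes V^{N+d}$ maps onto $R/J_q$, and hence onto $R/\mm^q$. Finally, choose $q$ with $a<q\leq pa$. Then $N+d\leq(4np(2c)^n+2)d$.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

\subsection{Transformations tangent to the identity}
The next lemma replaces the torsion-freeness of congruence subgroups. Its proof uses interpolation determinants, as in \cite{BP}.

\begin{lemma}\label{lem:tangent}
Let $V$ be a system that generates $a$-jets at a smooth point $x\in X$, where $a\geq1$, and put $L=L_V$. Let $c>0$, and let $r\geq8c$ be an integer. Let $\Sigma\subset\Bir(X)$ be a finite set of local isomorphisms at $x$, fixing $x$, such that all $g\in\Sigma$ satisfy
\[
g^*L\cdot L^{n-1}\leq ca^n\qquad\text{and}\qquad g^*f\equiv f\bmod\mm_x^r\quad\text{for all }f\in\OO_x.
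\]
Then $|\Sigma|\leq2(\dim V)^2$.
\end{lemma}

\begin{proof}
Let $E_N\subset K^\Sigma$ be the $K$-span of the vectors $(g^*f)_{g\in\Sigma}$ with $f\in V^N$, and let $\rho(N)=\dim_KE_N$. We claim that $\rho(4N)\leq2\rho(N)$.

The system $V^N$ generates $aN$-jets at $x$. Let $I$ be the kernel of the multiplication $\OO_x\otimes\OO_x\to\OO_x$. By Nakayama's lemma, $\OO_x\otimes V^N$ maps onto $(\OO_x\otimes\OO_x)/I^{aN+1}$. For $g\in\Sigma$, the homomorphism $h\otimes f\mapsto h\,g^*f$ sends $I$ into $\mm_x^r$. So for every $f\in\OO_x$ there are $h_i\in\OO_x$ and $v_i\in V^N$ such that
\[
g^*f\equiv\sum_ih_i\,g^*v_i\bmod\mm_x^{raN}\qquad\text{for all }g\in\Sigma.
\]
Take a non-zero determinant $\Lambda=\det(g_i^*f_j)$ of size $\rho(4N)$, with $g_i\in\Sigma$ and $f_j\in V^{4N}$. Its matrix is the sum of a matrix over $\OO_x$ of rank at most $\rho(N)$ and a matrix with entries in $\mm_x^{raN}$. Expanding by columns gives
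\[
\ord_x\Lambda\geq raN\big(\rho(4N)-\rho(N)\big).
\]

Pass to a model that is isomorphic to $X$ over $x$ and on which $L$ and all $g_i^*L$ are defined. The function $\Lambda$ defines an effective divisor of class $4N\sum_ig_i^*L$ with multiplicity $\ord_x\Lambda$ at $x$. Blow up $x$, with exceptional divisor $E$. The class $L-aE$ is nef, since $V$ generates $a$-jets. Intersecting the strict transform of the divisor with $(L-aE)^{n-1}$, we get
\[
a^{n-1}\ord_x\Lambda\leq4N\rho(4N)\,ca^n.
\]
As $r\geq8c$, the two inequalities prove the claim.

We have $E_{N+1}=E_1E_N$. If $E_{N+1}=E_N$, then $E_N$ is a subalgebra of $K^\Sigma$ that separates points, so it equals $K^\Sigma$. Thus $\rho(N)\geq\min(N+1,|\Sigma|)$. Choose $j$ with $\dim V\leq2^j<2\dim V$. By the claim, $\rho(4^j)\leq2^j\dim V\leq4^j$. Hence $|\Sigma|=\rho(4^j)\leq2(\dim V)^2$.
\end{proof}

\subsection{Growth of the reductions}
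We use the notation of Section~\ref{sec:reduction} and put $\delta_T(m)=\max_{g\in T^m}\delta(g)$. As in \cite{Cornulier,CX}, we avoid indeterminacy by counting points over finite fields.

\begin{proposition}\label{prop:reduction}
Let $G$ be as in Theorem~\ref{thm:corr}(2). There is a constant $b$ with the following property. For every large $m_0$ there are $m\in[m_0,m_0^2]$ and a point $s$ of $\Spec A$ over a finite field such that
\[
|T_s^m|\leq m^b\qquad\text{and}\qquad\max_{g\in T^m}\delta(g_s)=\delta_T(m).
\]
\end{proposition}

\begin{proof}
All constants below are independent of $m_0$ and $m$.

\emph{Step 1. Choice of a system.}

Let $v(m)$ be the maximum of $g_1^*H\cdots g_n^*H$ over $g_i\in T^m$. By Proposition~\ref{prop:poly} and \eqref{eq:siu}, we have $1\leq v(m)\leq m^{O(1)}$. So there is $c_1$ such that, for large $m_0$, some $m\in[m_0,m_0^2]$ satisfies $v(3m)\leq c_1v(m)$. Let $g_1,\dots,g_n\in T^m$ realise $v(m)$, and put
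\[
V=W\cdot g_1^*W\cdots g_n^*W,\qquad L=L_V,\qquad d=L^n.
\]
Then $v(m)\leq d\leq(n+1)^nv(m)$. For $g\in T^{2m}$ we have
\[
g^*L\cdot L^{n-1}\leq(n+1)^nv(3m)\leq c_2d,
\]
and so $g^*L\leq nc_2L$. Since $m$ is large, Proposition~\ref{prop:jets} gives a constant $C$ such that $U=V^{Cd}$ generically generates $a$-jets for $a=\lceil d^{1+1/n}\rceil$. With $c=c_2C^n$, we have
\begin{equation}\label{eq:almost}
g^*L_U\cdot L_U^{n-1}\leq cd^{n+1}\leq ca^n\qquad\text{for all }g\in T^{2m}.
\end{equation}

\emph{Step 2. Conditions for good reduction.}

Let $\F$ be the finite field of constants of $A$, over which $\XX$ is geometrically integral. Fix generators of the $\F$-algebra $A$. An element of $A[x]$ is \emph{small} if it is a polynomial of degree $m^{O(1)}$ in these generators and in the $x_i$. The torsion group $G$ acts birationally on the total space $\XX\otimes_{\F}\overline{\F}$. Apply Proposition~\ref{prop:poly} and Lemma~\ref{lem:delta} to this action. They show that each $g^*x_i$ with $g\in T^m$ is a quotient of small elements, which can be taken over $\F$ by linear algebra.

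Hence the products that span $U$ can be written as $P_j/Q$ with $P_j$ and $Q$ small, where $Q$ is a power of the product of the denominators of all the $g_i^*x_{i'}$. Consider a smooth point of a fibre at which $Q\neq0$. The $P_j/Q$ generate $a$-jets there if and only if the $P_j$ and the $x^IF$ with $|I|\leq a$ generate $a$-jets of $\mathbb A^{n+1}$. This says that a matrix of Taylor coefficients has rank $\binom{a+n+1}{n+1}=m^{O(1)}$. It holds at the generic point, so some minor $\Theta_1$ of that size is non-zero on $\XX$. This minor is small.

Choose $g\in T^m$ and $i$ with $\delta(g^*x_i)=\delta_T(m)$, and write $g^*x_i=P_0/Q_0$ with $P_0,Q_0$ small. The injective map \eqref{eq:rank} in degree $\delta_T(m)-1$ has a matrix of size $m^{O(1)}$ with small entries in $A$. Let $\Theta_2$ be a non-zero maximal minor. Let $\Theta_3$ be a non-zero partial derivative of $F$. The product $\Theta=QQ_0\Theta_1\Theta_2\Theta_3$ is small and non-zero on $\XX$.

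Suppose that $\Theta$ does not vanish at a point $x\in X_s$. Then $x$ is smooth, and
\[
U_s=(W\cdot g_{1,s}^*W\cdots g_{n,s}^*W)^{Cd}
\]
is a system of dimension $m^{O(1)}$ that generates $a$-jets at $x$. Also $\delta(g_s)\geq\delta_T(m)$ for the element $g$ chosen above. By Lemma~\ref{lem:semi}, the maximum of $\delta$ on $T_s^m$ equals $\delta_T(m)$, and \eqref{eq:almost} holds for $U_s$ and $T_s^{2m}$.

\emph{Step 3. Counting.}

Let $b_1$ be a large constant, and let $\F_q$ be an extension of $\F$ with $m^{b_1}\leq q\leq|\F|m^{b_1}$. By the Lang--Weil estimates \cite{LW}, a non-zero function of degree $D$ on $\XX$, or on a fibre over $\F_q$, vanishes on a proportion $O(D/q)$ of the $\F_q$-points, uniformly in the fibre. So there is an $\F_q$-point $s$ of $\Spec A$ with $\Theta\neq0$ on $X_s$.

For $\gamma\in T_s^m$, both $\delta(\gamma)$ and $\delta(\gamma^{-1})$ are at most $\delta_T(m)$. So $\gamma$ is a local isomorphism of $X_s$ outside the zero set of a non-zero function of degree $m^{O(1)}$. The exponents in these degree bounds do not depend on $b_1$. By averaging, if $b_1$ is large enough, there is $x\in X_s(\F_q)$ with $\Theta(x)\neq0$ at which at least half of the elements of $T_s^m$ are local isomorphisms.

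Put $r=\lceil8c\rceil$, and sort these elements by the values of $\gamma^*x_1,\dots,\gamma^*x_{n+1}$ modulo $\mm_x^r$. There are at most $q^{(n+1)r^n}$ classes. If $\Sigma$ is a class and $\gamma\in\Sigma$, then $\gamma^{-1}\Sigma\subset T_s^{2m}$ satisfies the hypotheses of Lemma~\ref{lem:tangent} for $U_s$, over $\overline{\F}$. Therefore
\[
|T_s^m|\leq4q^{(n+1)r^n}(\dim U_s)^2\leq m^{O(1)}.\qedhere
\]
\end{proof}

\subsection{Conclusion}
A finite symmetric set $S\ni1$ in a group is a \emph{$\kappa$-approximate group} if $S^2\subset S'S$ for a symmetric set $S'$ with $|S'|\leq\kappa$. We use the following theorem of Breuillard, Green and Tao \cite[Theorem~1.6]{BGT}. There is $c=c(\kappa)$ such that $S$ is covered by $c$ left cosets of a subgroup $\Gamma$, which has a normal subgroup $\Gamma_0\subset S^4$ with $\Gamma/\Gamma_0$ nilpotent of class at most $c$. The next consequence is close to the diameter bounds in \cite{BT}.

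\begin{lemma}\label{lem:diameter}
Let $G$ be a torsion group generated by $T$, and let $b>0$. For all large $m$, every quotient $\bar G$ of $G$ with $|\bar T^m|\leq m^b$ satisfies $\bar G=\bar T^{\lfloor m^{1/3}\rfloor}$.
\end{lemma}

\begin{proof}
By the pigeonhole principle, there is $\ell\in[m^{1/5},m^{1/4}]$ with $|\bar T^{5\ell}|\leq\kappa|\bar T^\ell|$, where $\kappa$ depends only on $b$. By Ruzsa's covering lemma, $\bar T^{2\ell}$ is a $2\kappa$-approximate group. Let $c,\Gamma,\Gamma_0$ be as above. The ball $\bar T^{2\ell}$ meets at most $c$ cosets of $\Gamma$, and $2\ell>c$ for large $m$. So $\Gamma$ has index at most $c$ in $\bar G$.

Let $G_1$ be the intersection of the finitely many subgroups of index at most $c$ in $G$. Let $G_2$ be the $(c+1)$-st term of its lower central series. The quotient $G_1/G_2$ is finitely generated, nilpotent and torsion, hence finite. So $i=[G:G_2]$ is finite, and it depends only on $G$ and $b$. The image of $G_2$ lies in $\Gamma_0\subset\bar T^{8\ell}$. Hence $\bar G=\bar T^{i+8\ell}$, and $i+8\ell\leq m^{1/3}$ for large $m$.
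\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:corr}(2)]
Let $m_0$ be large, and let $m$ and $s$ be given by Proposition~\ref{prop:reduction}. By Lemma~\ref{lem:diameter}, every element of $G_s$ is the reduction of a word of length at most $m^{1/3}\leq m_0-1$. By Lemma~\ref{lem:semi},
\[
\delta_T(m_0)\leq\delta_T(m)=\max_{g\in T^m}\delta(g_s)\leq\delta_T(m_0-1).
\]
So $\delta_T$ is eventually constant, and $G$ is bounded by Lemma~\ref{lem:delta}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use induction on $n$, for all fields of characteristic $p$ at once. The case $n=0$ is trivial. By Remark~\ref{rem:closed}, we may assume that $k$ is algebraically closed. Let $G<\Bir(X)$ be a finitely generated torsion group. By Theorem~\ref{thm:corr}, after passing to a subgroup of finite index, $G$ is bounded or imprimitive. In the first case it is finite by Lemma~\ref{lem:bounded}.

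In the second case, let $K''\subset K'$ be as in the definition of imprimitivity. By induction, $G$ has finite image in $\Aut(K''/k)$. The kernel is therefore finitely generated. It embeds in $\Aut(K'/K'')$, and $K'$ has transcendence degree less than $n$ over $K''$. By induction again, the kernel is finite.
\end{proof}

\section{Proofs of Corollary~\ref{cor:favre} and Theorem~\ref{thm:general}}\label{sec:last}

\begin{proof}[Proof of Corollary~\ref{cor:favre}]
All powers of an element of $G$ are defined over one finite field, and $\delta$ is bounded on them. So there are finitely many of them. Thus $G$ is a torsion group, and it is finite by Theorem~\ref{thm:main}. It acts by automorphisms on the normalisation in $K$ of any projective model of the fixed field $K^G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $G<\Bir(X)$ be a finitely generated torsion group. By Theorem~\ref{thm:main} and Remark~\ref{rem:closed}, we may assume that $k$ is algebraically closed of characteristic zero. In Section~\ref{sec:reduction}, choose a closed point $s$ of residue characteristic $p>2$. The group $G_s$ is finite by Theorem~\ref{thm:main}. We show that $G\to G_s$ is injective by Minkowski's argument, as in \cite{BL}.

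Let $(\OO,\mathfrak n)$ be the local ring of $\XX$ at the generic point of $X_s$. It is regular, $p\notin\mathfrak n^2$, and $\mathfrak n$ is generated by elements of $A$. Suppose that an element $g$ of the kernel has prime order $\ell$. Put $D=g^*-1$, and let $j\geq1$ be maximal with $D(\OO)\subset\mathfrak n^j$. Since $D$ is $A$-linear, $D^i(\OO)\subset\mathfrak n^{ij}$. We have $\ell D=-\sum_{i\geq2}\binom\ell iD^i$. If $\ell\neq p$, this gives $D(\OO)\subset\mathfrak n^{2j}$. If $\ell=p$, it gives $pD(\OO)\subset\mathfrak n^{j+2}$, so $D(\OO)\subset\mathfrak n^{j+1}$. Both contradict the choice of $j$.

Now let $G<\Aut_k(S)$ be a finitely generated torsion group, and let $I$ be the nilradical of $S$. Apply the first part to the irreducible components of $\Spec S$. After passing to a subgroup of finite index, $G$ acts trivially on $S/I$. It then acts linearly on the finite $S/I$-module $I/I^2$, whose endomorphism algebra satisfies a polynomial identity. Torsion groups of units of such algebras are locally finite \cite{Procesi}. So a further subgroup of finite index acts trivially on $I/I^2$, and hence on all $I^i/I^{i+1}$. This subgroup is nilpotent, finitely generated and torsion, so it is finite.
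\end{proof}

\end{document}
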